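\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rO}{\mathrm{O}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bfseries Universal relaxation of pulled fronts to all orders}
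\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Ebert and van Saarloos predicted that the speed of a pulled front emerging from steep initial data relaxes according to a universal algebraic law. We prove this law for marginally stable fronts in parabolic systems of any order, without using a comparison principle. Whenever a steep solution approaches the front with Bramson's delay, its position and profile have complete asymptotic expansions in powers of $t^{-1/2}$ and $\log t$. We compute the coefficients of $t^{-1/2}$ and $t^{-1}\log t$ in the position, as well as their analogues for the phase in gauge invariant systems. Together with known selection theorems, this yields the expansions for open sets of initial data. The proof uses a far-field/core decomposition twice, first for the resolvent and then for the nonlinear problem in the delayed frame.
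\end{abstract}

\section{Introduction}

Parabolic systems
\begin{align}
u_t=P(\partial_x)u+f(u),\qquad u(x,t)\in\K^n, \label{e:pde}
\end{align}
are the basic models for the invasion of an unstable state $u=0$. Here $P(\nu)=\sum_{j=0}^{2m}P_j\nu^j$ is a matrix polynomial, the eigenvalues of $(-1)^mP_{2m}$ have negative real part, and $f$ is smooth with $f(0)=0$. We allow two settings. Either $\K=\R$, as in reaction-diffusion systems, or $\K=\C$ and $f(e^{i\alpha}u)=e^{i\alpha}f(u)$ for real $\alpha$, as in Ginzburg-Landau equations.

An invasion front is \emph{pulled} if its speed $c_*$ and spatial decay rate $\eta$ are those predicted by the linearization at $u=0$. Such fronts are approached slowly. Using matched asymptotics, Ebert and van Saarloos \cite{EvS} predicted that, for steep initial data, the front position $\sigma(t)$ obeys
\begin{align}
\sigma'(t)=c_*-\frac{3}{2\eta t}+\frac{3\sqrt\pi}{2\eta^2\sqrt D}\,\frac1{t^{3/2}}+\dots, \label{e:EvS}
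\end{align}
where $D$ is read off from the linear dispersion relation. The displayed terms should be independent of the nonlinearity, of the initial data, and of the level set that defines $\sigma$. They also predicted that the instantaneous speed determines the profile up to errors of order $t^{-2}$. A corresponding law for the phase of pattern-forming fronts was proposed in \cite{Storm}; see \cite{vS} for a review. Berestycki, Brunet, and Derrida \cite{BBD1,BBD2} later found a further term in $\sigma$, of order $t^{-1}\log t$, and predicted its coefficient.

For the Fisher-KPP equation, the logarithmic delay contained in \eqref{e:EvS} is due to Bramson \cite{Bramson}; see also \cite{HNRR,NRR1}. Nolen, Roquejoffre, and Ryzhik \cite{NRR2} proved the $t^{-1/2}$ correction to $\sigma$. Graham \cite{Graham} proved the $t^{-1}\log t$ correction and predicted an expansion to all orders. These works rely on the maximum principle. In its absence, Avery and Scheel \cite{ASsel} and Avery \cite{Avery} showed that open sets of steep data stay close to a logarithmically delayed front; see \cite{AHS} for a survey. To our knowledge, the $t^{-3/2}$ term in \eqref{e:EvS} has not been established for any equation without a comparison principle, and an expansion to all orders has not been established even for the Fisher-KPP equation. We obtain both here.

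Our hypotheses are the marginal stability assumptions of \cite{ASsel,Avery}, with a weaker condition on the wake. We write $N(u)=f(u)-f'(0)u$.

\begin{hyp}[Linear spreading speed]\label{h:1}
There are $c_*\in\R$ and $\eta>0$ such that $A(\nu)=P(\nu)+c_*\nu+f'(0)$ has the following properties. Zero is an algebraically simple eigenvalue of $A(-\eta)$. With this exception, all eigenvalues of $A(-\eta+i\zeta)$, $\zeta\in\R$, have negative real part. The eigenvalue of $A(-\eta-z)$ which continues zero satisfies
\begin{align}
\Lambda(z)=Dz^2+D_3z^3+\rO(z^4),\qquad \Re D>0.
\end{align}
\end{hyp}

For $\K=\C$, an oscillatory leading edge is reduced to this form by a substitution $u\mapsto e^{i(k_*x+\Omega t)}u$, which preserves the class \eqref{e:pde}.

\begin{hyp}[Critical front]\label{h:2}
There is a bounded solution $q$ of $A(\partial_\xi)q+N(q)=0$ with $e^{\eta\xi}q(\xi)=\xi e_0+\rO(1)$ as $\xi\to\infty$, where $0\neq e_0\in\ker A(-\eta)$. As $\xi\to-\infty$, $q-q_-\to0$ for some constant or periodic function $q_-$.
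\end{hyp}

Let $L=A(\partial_\xi)+N'(q)$ and $L_-=A(\partial_\xi)+N'(q_-)$. These operators are linear over $\R$, and spectral statements refer to their complexifications.

\begin{hyp}[Wake]\label{h:3}
There is $\delta_0>0$ such that, for each $\delta\in(0,\delta_0]$, the spectrum of $e^{\delta\xi}L_-e^{-\delta\xi}$ on bounded continuous functions lies in the open left half plane.
\end{hyp}

\begin{hyp}[No eigenvalues or resonances]\label{h:4}
For $\Re\lambda\geq0$, the equation $L\phi=\lambda\phi$ has no nonzero solution that is $\rO(e^{-\eta\xi})$ as $\xi\to\infty$ and $\rO(e^{-\delta_0\xi})$ as $\xi\to-\infty$.
\end{hyp}

We call the wake \emph{exponentially stable} if Hypothesis \ref{h:3} also holds for $\delta=0$. In that case, for small $\delta_0$, it is enough to check Hypothesis \ref{h:4} for solutions bounded at $-\infty$. Hypothesis \ref{h:3} also admits neutrally stable wakes which carry disturbances away from the interface.

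We consider bounded solutions $u$ on $\R\times[0,\infty)$ that are \emph{steep}, meaning that
\begin{align}
|u(x,0)|\leq Ce^{-(\eta+\kappa)x} \label{e:steep}
\end{align}
for a small $\kappa>0$. Given $x_0,\alpha_0\in\R$, we set
\begin{align}
\sigma_0(t)=c_*t-\frac{3}{2\eta}\log t+x_0,\qquad U(\xi,t)=e^{-i\alpha_0}u(\xi+\sigma_0(t),t).
\end{align}
All phases are understood to be zero when $\K=\R$. We say that $u$ \emph{converges to the front} if, for some $x_0,\alpha_0$ and every $R>0$,
\begin{align}
\lim_{t\to\infty}\ \sup_{\xi\geq-R\log t}\big(1+e^{(\eta-\kappa)\xi}\big)\,|U(\xi,t)-q(\xi)|=0. \label{e:conv}
\end{align}
To define the position, fix a $\K$-linear functional $p:\K^n\to\K$ with $pq'(0)\neq0$. If $\K=\C$, we require that $pq'(0)$ and $ipq(0)$ be linearly independent over $\R$. For large $t$, let $(\sigma(t),\alpha(t))$ be the solution near $(\sigma_0(t),\alpha_0)$ of
\begin{align}
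p\,u(\sigma(t),t)=e^{i\alpha(t)}p\,q(0). \label{e:level}
\end{align}
Since $q$ may be translated, this covers every transverse level set. Our main result is the following.

\begin{thm}\label{t:main}
Assume Hypotheses \ref{h:1}--\ref{h:4}. There is $\kappa_0>0$ such that the following holds for $0<\kappa\leq\kappa_0$. If a bounded solution of \eqref{e:pde} satisfies \eqref{e:steep} and \eqref{e:conv}, then there are polynomials $\Theta_j$ such that
\begin{align}
\Theta(t):=\eta\big(\sigma(t)-c_*t\big)+i\alpha(t)\ \sim\ -\frac32\log t+\sum_{j=0}^\infty\Theta_j(\log t)\,t^{-j/2} \label{e:exp}
\end{align}
as $t\to\infty$. The expansion may be differentiated any number of times. The polynomial $\Theta_0$ is constant, and, with $\Re\sqrt D>0$,
\begin{align}
\Theta_1=-\frac{3\sqrt\pi}{\eta\sqrt D},\qquad
\Theta_2(\log t)=\frac{9}{8\eta^2D}\Big(4+\frac{D}{|D|}-6\log2+\frac{\eta D_3}{D}\Big)\log t+\mathrm{const}. \label{e:coeff}
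\end{align}
For every small $\delta>0$, the profile $y(\xi,t)=e^{-i\alpha(t)}u(\xi+\sigma(t),t)-q(\xi)$ has a complete expansion in powers of $t^{-1/2}$ and $\log t$ in the norm $\sup_\xi(e^{\delta\xi}+e^{(\eta-\kappa)\xi})|y|$. In this norm,
\begin{align}
y(\cdot,t)=(\sigma'(t)-c_*)\,q_1+\alpha'(t)\,q_2+\rO(t^{-2}), \label{e:shape}
\end{align}
where $q_1,q_2$ are the unique solutions of finite norm to $Lq_1=-q'$, $Lq_2=iq$, $pq_j(0)=0$. The term with $q_2$ is absent if $\K=\R$.
\end{thm}

For $\K=\R$, the expansion begins
\begin{align}
\sigma(t)=c_*t-\frac{3}{2\eta}\log t+x_0-\frac{3\sqrt\pi}{\eta^2\sqrt{Dt}}+\frac{9}{8\eta^3D}\Big(5-6\log2+\frac{\eta D_3}{D}\Big)\frac{\log t}{t}+\rO(t^{-1}). \label{e:real}
\end{align}
Its derivative is \eqref{e:EvS}, and \eqref{e:shape} is the predicted law for the profile. The coefficient of $t^{-1}$ cannot be universal, since it changes under a shift of time. For $\K=\C$, the real and imaginary parts of $\Theta_1$ give the law of \cite{Storm}. We have not seen the complex form of $\Theta_2$ stated before.

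When the wake is exponentially stable, it is enough that the solution remain near the front.

\begin{thm}\label{t:close}
Assume Hypotheses \ref{h:1}--\ref{h:4} with $\K=\R$ and an exponentially stable wake, and let $0<\kappa\leq\kappa_0$. There is $\eps>0$ such that every bounded solution satisfying \eqref{e:steep} and, for some $x_0$,
\begin{align}
\limsup_{t\to\infty}\ \sup_{\xi\in\R}\big(1+e^{(\eta-\kappa)\xi}\big)\,|U(\xi,t)-q(\xi)|\leq\eps \label{e:close}
\end{align}
satisfies \eqref{e:conv}, with a possibly different $x_0$. In particular, Theorem \ref{t:main} applies to it.
\end{thm}

Condition \eqref{e:close} is supplied by the selection theorems \cite[Theorem 1]{ASsel}, for scalar equations of order $2m$, and \cite[Theorem 1]{Avery}, for reaction-diffusion systems. Both assume Hypotheses \ref{h:1}--\ref{h:4} with a constant, exponentially stable wake. We use them in the following form. For every $\eps>0$, there is a set of initial data whose solutions satisfy \eqref{e:close}. This set contains data that vanish for large $x$, and it is open in a supremum norm whose weight is bounded on the left and is $e^{\eta x}$ times a power of $x$ on the right. Restricting to steep data, we obtain the following consequence.

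\begin{corollary}\label{c:open}
In the settings of \cite{ASsel,Avery}, the expansions \eqref{e:exp}--\eqref{e:real} hold on a set of initial data which is open in the norm $\sup_x(1+e^{(\eta+\kappa)x})|u_0(x)|$ and contains data that vanish for large $x$.
\end{corollary}

One example is the extended Fisher-KPP equation $u_t=-b^2u_{xxxx}+u_{xx}+u-u^3$ for small $b\neq0$, where the hypotheses were verified in \cite{AG}. There $D=\sqrt{1-12b^2}$, $\eta^2=(1-D)/(6b^2)$, and $D_3=-4b^2\eta$. For $u_t=u_{xx}+u-u^2$, data with values in $[0,1]$ that differ from a step function on a compact set satisfy \eqref{e:conv}. Indeed, $U\to q$ uniformly and $U\leq C\xi e^{-\xi}$ for $\xi\geq1$ \cite{Bramson,HNRR,NRR1}. Theorem \ref{t:main} then gives an expansion to all orders, as predicted in \cite{Graham}.

The scope of these results has two limits. Outside the cases just listed, and in particular for $\K=\C$, convergence to the front is an assumption that we do not prove; see \cite{ACR} for a discussion of selection for pattern-forming fronts. We also do not treat modulated fronts without gauge symmetry, or chaotic wakes.

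\subsection{Preliminaries}

\noindent\textbf{Choice of coordinates and general approach.} Let $\omega$ be a smooth positive weight with $\omega=1$ for $\xi\leq-1$ and $\omega=e^{\eta\xi}$ for $\xi\geq0$. We use the weighted linearizations at the front and at the unstable state,
\begin{align}
\cL=\omega L\omega^{-1},\qquad \cA=A(\partial_\xi-\eta).
\end{align}
We take two ideas from the analysis of the critical Ginzburg-Landau front by Avery and Scheel \cite{ASGL}. The first, which also appears in \cite{ASres}, is to continue the resolvent of $\cL$ analytically in $\sqrt\lambda$ by a far-field/core decomposition. This gives the sharp decay rate $t^{-3/2}$ and, with no extra work, a complete expansion of $e^{\cL t}$ on localized data. The second is that outward transport makes a neutral wake decay in norms which permit growth on the left. The permitted growth is algebraic in \cite{ASGL} and weakly exponential here.

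The expansion of $e^{\cL t}$ cannot be applied directly, because the delayed frame introduces a drift term that is not localized. In \cite{NRR2,Graham,ASsel}, the drift is handled by constructing approximate solutions on the diffusive scale $\xi\sim\sqrt t$. We instead make a second far-field/core decomposition, this time of the solution itself. In the far field the drift is a translation, which commutes with $e^{\cA t}$. Its effect on the core is then an explicit integral operator that gains a factor $t^{-1/2}$. The result is a closed equation near the interface which improves any expansion by half an order.

To identify the coefficients, we use a Laplace transform identity. This identity, and the idea of cancelling its singularities, are due to Berestycki, Brunet, and Derrida \cite{BBD1,BBD2}. Their computation presupposes an expansion, which is what the first part of our argument provides.

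\medskip
\noindent\textbf{Outline of the paper.} Section \ref{s:res} treats the resolvent of $\cL$. Section \ref{s:lin} derives expansions of the semigroups and of the associated Duhamel integrals. In Section \ref{s:nl} we expand the solution in the delayed frame and prove Theorem \ref{t:close}. In Section \ref{s:coeff} we compute the coefficients and prove Theorem \ref{t:main}.

\medskip
\noindent\textbf{Function spaces.} Let $\rho_{r_-,r_+}(\xi)$ equal $e^{r_-\xi}$ for $\xi\leq0$ and $e^{r_+\xi}$ for $\xi\geq0$. The space $C^k_{r_-,r_+}$ consists of the $C^k$ functions for which $\sum_{j\leq k}\sup\rho_{r_-,r_+}|\partial^jg|$ is finite. On each of these spaces, $\cL$ and $\cA$ are sectorial, and the semigroups they generate on different spaces are consistent; see \cite{Friedman,Lunardi} for the standard parabolic theory used here and below.

We fix $\kappa_0\leq\eta/4$ so that $z=0$ is the only zero of $\det A(-\eta-z)$ with $|\Re z|\leq\kappa_0$, and we fix $0<\kappa\leq\kappa_0$. Let $\Delta=(0,\delta_0]$, except in the proof of Theorem \ref{t:close}, where $\Delta=\{0\}$. We use the Fr\'echet spaces
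\begin{align}
\cX_\pm=\bigcap_{k\geq0,\ \delta\in\Delta}C^k_{\delta,\pm\kappa},\qquad \cY_\pm=\bigcap_{k\geq0}C^k_{\mp\kappa,\pm\kappa}.
\end{align}
The sign $+$ indicates localization and the sign $-$ permits growth. Since $3\kappa\leq\eta$ and $\delta/2\in\Delta$ for $\delta\in\Delta$, the componentwise product $(v,\tilde v)\mapsto\omega^{-1}v\tilde v$ is continuous from $\cX_-\times\cX_-$ to $\cX_+$.

\medskip
\noindent\textbf{Additional notation.} Functions of time take values in a Banach or Fr\'echet space and are locally bounded. We write $g\in\cO^\beta$ if $g=\rO(t^{-\beta+\epsilon})$ as $t\to\infty$, in each norm and for each $\epsilon>0$. We write $g\in\cP^\beta$ if
\begin{align}
g(t)=\sum_{\text{finite}}t^{-j/2}(\log t)^k\,g_{jk}+\cO^\beta,\qquad j\in\mathbb Z,\ k\geq0,
\end{align}
and we set $\cP^\infty=\bigcap_\beta\cP^\beta$. The coefficients with $j/2<\beta$ are unique, so membership in $\cP^\beta$ may be checked one norm at a time.

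We let $d=\dim_\R\K$, $\theta=3/(2\eta)$, $\langle\xi\rangle=(1+\xi^2)^{1/2}$, and $T_hg=g(\cdot+h)$. The space of bounded operators from $Y$ to $Y'$ is $\cB(Y,Y')$. Finally, $\chi$ is a smooth cutoff with $\chi=0$ for $\xi\leq0$ and $\chi=1$ for $\xi\geq1$. The differential operator
\begin{align}
\cM:=\cL\chi-\chi\cA=[\cA,\chi]+\chi N'(q)
\end{align}
has coefficients supported in $\xi\geq0$ which are $\rO(\langle\xi\rangle e^{-\eta\xi})$, as are their derivatives. It therefore maps $\cY_-$ continuously into $\cX_+$.

\section{Resolvent estimates for $\cL$}\label{s:res}

In this section we fix $\delta\in\Delta$ and $k\geq0$. The complexification of $\cA$ is $\cA$ if $\K=\R$, and $\cA\oplus\bar\cA$ if $\K=\C$. It therefore has $d$ critical eigenvalue branches: $\Lambda$ and, if $d=2$, the branch with conjugate Taylor coefficients. Equating these to $\gamma^2$ gives analytic functions
\[
z_1(\gamma)=\gamma/\sqrt D+\rO(\gamma^2),\qquad z_2(\gamma)=\gamma/\sqrt{\bar D}+\rO(\gamma^2),
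\]
and analytic eigenvectors $e_j(\gamma)$, such that $\phi_j(\xi;\gamma)=e_j(\gamma)e^{-z_j(\gamma)\xi}$ solves $\cA\phi_j=\gamma^2\phi_j$ for $1\leq j\leq d$.

For small $\gamma\neq0$, the $2d$ functions $\phi_j(\cdot;\pm\gamma)$ are the only modes with exponents in the strip $|\Re z|\leq\kappa$. At $\gamma=0$ they are replaced by $e_j(0)$ and by functions of the form $\xi e_j(0)+\mathrm{const}$. Since $N'(q)$ decays at a rate larger than $2\kappa$, variation of constants shows that every solution of $\cL\phi=\gamma^2\phi$ which is $\rO(e^{\kappa\xi})$ at $+\infty$ equals a combination of these modes plus $\rO(e^{-\kappa\xi})$. The same argument applies to $\omega q$ and its derivatives, and gives $\omega q'=-\eta\xi e_0+\rO(1)$.

Let $\Sigma_\vartheta=\{\lambda\neq0:|\arg\lambda|\leq\pi/2+\vartheta\}$. Since $|\arg\sqrt D|<\pi/4$, we may take $\vartheta>0$ so small that
\begin{align}
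\Re z_j(\gamma)>0>\Re z_j(-\gamma)\quad\text{for small $\gamma$ with $\Re\gamma>0$, $\gamma^2\in\Sigma_\vartheta$.} \label{e:split}
\end{align}

\begin{lemma}\label{l:fred}
For small $\vartheta>0$ and $\lambda\in\Sigma_\vartheta$, the operator $\cL-\lambda:C^{k+2m}_{\delta,0}\to C^k_{\delta,0}$ is Fredholm of index $0$. For small $|\lambda|$, the operator $\cL-\lambda:C^{k+2m}_{\delta,\pm\kappa}\to C^k_{\delta,\pm\kappa}$ is Fredholm of index $\mp d$.
\end{lemma}
\begin{proof}
By Palmer's theorem \cite{Palmer1,Palmer2}, the operator is Fredholm if neither weighted limiting equation has a purely imaginary (Floquet) exponent. Its index is then the difference of the two Morse indices.

At $-\infty$, Hypothesis \ref{h:3} and sectoriality exclude imaginary exponents for $\lambda$ in $\Sigma_\vartheta$ and near $0$. At $+\infty$, with weight $0$, they occur exactly when $\lambda$ or $\bar\lambda$ is an eigenvalue of some $A(-\eta+i\zeta)$. These eigenvalues avoid $\Sigma_\vartheta$ for small $\vartheta$, by Hypothesis \ref{h:1} and the expansion $\Lambda(-i\zeta)=-D\zeta^2+\rO(\zeta^3)$. As $\Sigma_\vartheta$ is connected and $\cL-\lambda$ is invertible for large positive $\lambda$, the index is $0$.

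With weights $\pm\kappa$ there are no imaginary exponents for small $|\lambda|$, so we may compute the index at $\lambda=\gamma^2$ with $\gamma>0$ small. By \eqref{e:split}, changing the weight from $0$ to $\kappa$ excludes the $d$ modes $\phi_j(\cdot;\gamma)$. Changing it to $-\kappa$ admits the $d$ modes $\phi_j(\cdot;-\gamma)$.
\end{proof}

\begin{prop}\label{p:res}
For small $\vartheta>0$, the set $\Sigma_\vartheta$ lies in the resolvent set of $\cL$ on $C^k_{\delta,0}$. The map
\[
\gamma\mapsto(\cL-\gamma^2)^{-1}\in\cB(C^k_{\delta,\kappa},C^k_{\delta,-\kappa}),
\]
defined for $\Re\gamma>0$ and $\gamma^2\in\Sigma_\vartheta$, extends analytically to a neighborhood of $\gamma=0$.
\end{prop}
\begin{proof}
To solve $(\cL-\gamma^2)\phi=g$ with $g\in C^k_{\delta,\kappa}$, we make the far-field/core ansatz
\begin{align}
\phi=\phi_c+\sum_{j=1}^d\beta_j\chi\phi_j(\cdot;\gamma),\qquad\phi_c\in C^{k+2m}_{\delta,\kappa},\quad\beta_j\in\C. \label{e:ansatz}
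\end{align}
The equation becomes
\[
(\cL-\gamma^2)\phi_c+\sum_j\beta_j\cM\phi_j(\cdot;\gamma)=g.
\]
The left side defines an analytic family of operators from $C^{k+2m}_{\delta,\kappa}\times\C^d$ to $C^k_{\delta,\kappa}$, of index $0$ by Lemma \ref{l:fred}. A kernel element at $\gamma=0$ gives a solution of $\cL\phi=0$ that is bounded at $+\infty$. Hypothesis \ref{h:4} gives $\phi=0$, and hence $\beta_j=0$ and $\phi_c=0$. The family is thus invertible for small $\gamma$, and $\phi\in C^k_{\delta,-\kappa}$ depends analytically on $\gamma$.

For $\gamma$ as in \eqref{e:split}, any element of the kernel of $\cL-\gamma^2$ in $C^k_{\delta,0}$ has the form \eqref{e:ansatz}, and therefore vanishes. By Lemma \ref{l:fred}, $\gamma^2$ lies in the resolvent set. Since $\phi\in C^{k+2m}_{\delta,0}$, it equals $(\cL-\gamma^2)^{-1}g$.

The remaining spectrum in $\Sigma_\vartheta$ consists of isolated eigenvalues in a compact set. By Hypothesis \ref{h:4} they have negative real part, so we remove them by decreasing $\vartheta$.
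\end{proof}

\begin{lemma}\label{l:iso}
The map $\phi\mapsto(\cL\phi,p\phi(0))$ is an isomorphism from $C^{k+2m}_{\delta,-\kappa}$ to $C^k_{\delta,-\kappa}\times\K$.
\end{lemma}
\begin{proof}
A kernel element of $\cL$ satisfies $\phi=\beta\xi e_0+\rO(1)$ at $+\infty$ for some $\beta\in\K$. Subtracting a real linear combination of $\omega q'$ and, if $d=2$, of $i\omega q$, we obtain a solution bounded at $+\infty$. It vanishes by Hypothesis \ref{h:4}. So these $d$ functions span the kernel, and $\cL$ is onto by Lemma \ref{l:fred}. By the choice of $p$, the map $\phi\mapsto p\phi(0)$ is a bijection from the kernel to $\K$.
\end{proof}

\section{Linear estimates}\label{s:lin}

\subsection{Large time expansions of the semigroups}

\begin{prop}\label{p:L}
For $\delta\in\Delta$ and $k\geq0$, the function $\tau\mapsto e^{\cL\tau}\in\cB(C^k_{\delta,\kappa},C^k_{\delta,-\kappa})$ belongs to $\cP^\infty$ and is $\rO(\langle\tau\rangle^{-3/2})$.
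\end{prop}
\begin{proof}
Only $\tau\geq1$ needs attention. We write $e^{\cL\tau}=\frac1{2\pi i}\int e^{\lambda\tau}(\lambda-\cL)^{-1}d\lambda$, integrating along the boundary of $\Sigma_\vartheta$ with a small arc around the origin. By Proposition \ref{p:res}, the resolvent is bounded near the origin in the stated norm, so the arc can be shrunk to a point. For any $J$, on the two rays,
\[
(\lambda-\cL)^{-1}=\sum_{j<J}R_j\lambda^{j/2}+\rO(|\lambda|^{J/2}).
\]
The remainder contributes $\rO(\tau^{-1-J/2})$. By Hankel's formula, the $j$th term contributes $R_j\tau^{-1-j/2}/\Gamma(-j/2)$, which vanishes for even $j$.
\end{proof}

\begin{prop}\label{p:A}
For $j,k\geq0$, the function $\tau\mapsto\partial_\xi^je^{\cA\tau}\in\cB(C^{k+j}_{-\kappa,\kappa},C^k_{\kappa,-\kappa})$ belongs to $\cP^\infty$ and is $\rO(\langle\tau\rangle^{-(j+1)/2})$. For $j\geq1$ it is $\rO(\langle\tau\rangle^{-3/2})$. Moreover, $e^{\cA\tau}:C^0_{-\kappa,\kappa}\to L^\infty$ is bounded uniformly in $\tau\geq0$.
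\end{prop}
\begin{proof}
Let $G(\tau,x)$ be the convolution kernel of $e^{\cA\tau}$, and let $\tau\geq1$. By Hypothesis \ref{h:1} and parabolicity, there are small $\zeta_0,c>0$ such that, uniformly in $x$,
\[
\partial_x^jG(\tau,x)=\frac1{2\pi}\int_{|\zeta|<\zeta_0}(i\zeta)^je^{i\zeta x+\tau\Lambda(-i\zeta)}\Pi(\zeta)\,d\zeta+\rO(e^{-c\tau}).
\]
Here $\Pi(\zeta)$ is the spectral projection of the critical eigenvalue. This gives $\sup_x|\partial_x^jG|\leq C\tau^{-(j+1)/2}$, which implies the first and the last bound.

Now substitute $\zeta=\tau^{-1/2}\tilde\zeta$ and Taylor expand $e^{i\zeta x+\tau\Lambda(-i\zeta)}\Pi(\zeta)$ in $\tau^{-1/2}$. The coefficient of $\tau^{-l/2}$ is $e^{-D\tilde\zeta^2}$ times a polynomial in $(\tilde\zeta,x)$ with parity $(-1)^l$ in $\tilde\zeta$. The remainder of order $J$ is at most $C\tau^{-J/2}\langle x\rangle^J\langle\tilde\zeta\rangle^{3J}e^{-c\tilde\zeta^2}$. Odd integrands do not contribute. Hence $\partial_x^jG$ has an expansion in the powers $\tau^{-1/2},\tau^{-3/2},\dots$, whose coefficients and remainders grow polynomially in $x$. The exponential weights absorb this growth. For $j\geq1$, the bound already proved shows that the term $\tau^{-1/2}$ is absent.
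\end{proof}

\subsection{Expansions of Duhamel integrals}

The next lemma is an elementary case of the singular asymptotics lemma of \cite{BS}. We include its proof.

\begin{lemma}\label{l:mellin}
If $g\in\cP^\beta$ is defined on $[0,\infty)$ and $\Phi\in C^\infty([0,\frac12])$, then $\int_0^{t/2}\Phi(s/t)g(s)\,ds\in\cP^{\beta-1}$.
\end{lemma}
\begin{proof}
Suppose first that $g\in\cO^\beta$. Let $J$ be the least nonnegative integer with $J\geq\beta-1$, and write $\Phi(r)=\sum_{j<J}\Phi_jr^j+\rO(r^J)$. For $j<J$, the integral $\int_0^{t/2}s^jg\,ds$ is a constant plus $\cO^{\beta-1-j}$. The remainder is bounded by $Ct^{-J}\int_0^{t/2}s^J\|g\|\,ds\in\cO^{\beta-1}$.

It remains to consider $g(s)=s^{-\mu}(\log s)^k$ for $s\geq1$, with $g=0$ for $s<1$ and $2\mu\in\mathbb Z$. The integral is then
\[
t^{1-\mu}\int_{1/t}^{1/2}\Phi(r)\,r^{-\mu}(\log t+\log r)^k\,dr.
\]
We expand $\Phi$ to high order. The monomials integrate explicitly to terms of the required form. The remainder gives a polynomial in $\log t$, up to an error of arbitrarily high order.
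\end{proof}

\begin{lemma}\label{l:conv}
Let $K\in\cP^\infty$ be defined on $[0,\infty)$ with values in $\cB(Y,Y')$, let $g\in\cP^\beta(Y)$, and let $j\geq0$. Write
\[
\int_1^t\Big(\log\frac ts\Big)^jK(t-s)g(s)\,ds=I_1(t)+I_2(t),
\]
where $I_1$ and $I_2$ are the contributions of $s\leq t/2$ and $s\geq t/2$. If $\beta=\infty$, then $I_1,I_2\in\cP^\infty$. If $K=\rO(\tau^{-3/2})$, then $I_1\in\cP^{\beta+1/2}$ and $I_2\in\cP^\beta$; if in addition $j\geq1$, then $I_2\in\cP^{\beta+1/2}$.
\end{lemma}
\begin{proof}
In $I_1$ we may replace $K$ by a finite part of its expansion, with an error of arbitrarily high order. For a term $\tau^{-\mu}(\log\tau)^k$, we write $t-s=t(1-s/t)$ and $\log(t/s)=\log t-\log s$. This gives a sum of expressions
\[
t^{-\mu}(\log t)^{k'}\int_1^{t/2}\Phi(s/t)(\log s)^{j'}g(s)\,ds
\]
with $\Phi$ smooth. They lie in $\cP^{\beta-1+\mu}$ by Lemma \ref{l:mellin}. If $K=\rO(\tau^{-3/2})$, only $\mu\geq3/2$ occurs.

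In $I_2$ we put $\tau=t-s$. If $g$ is a single term of an expansion, then $(\log\frac t{t-\tau})^jg(t-\tau)$ is a sum of expressions $t^{-\mu}(\log t)^{k'}\Phi(\tau/t)$ with $\Phi$ smooth. Lemma \ref{l:mellin}, applied to $K$, gives $I_2\in\cP^\infty$. If $g\in\cO^\beta$, then
\[
\|I_2(t)\|\leq Ct^{-\beta+\epsilon}\int_0^{t/2}(\tau/t)^j\|K(\tau)\|\,d\tau .
\]
For $K=\rO(\tau^{-3/2})$, the last integral is bounded if $j=0$ and is $\rO(t^{-1/2})$ if $j\geq1$. For general $K\in\cP^\infty$ it grows at most polynomially, which suffices when $\beta=\infty$.
\end{proof}

We apply this lemma to the operators
\begin{align}
\cR g=\int_1^te^{\cL(t-s)}g(s)\,ds,\quad
\cK_0g=\int_1^te^{\cA(t-s)}g(s)\,ds,\quad
\cK g=\int_1^tT_{-\theta\log(t/s)}e^{\cA(t-s)}g(s)\,ds.
\end{align}

\begin{prop}\label{p:duh}
The following statements hold.
\begin{enumerate}
\item[(i)] $\cR$ maps $\cP^\beta(\cX_+)$ into $\cP^\beta(\cX_-)$.
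\item[(ii)] If $g\in\cP^\beta(\cY_+)$ is bounded, then $(\cK-\cK_0)g\in\cP^{\beta+1/2}(\cY_-)$. If $\beta=\infty$, then $\cK g\in\cP^\infty(\cY_-)$.
\item[(iii)] If $g\in\cY_+$, then $T_{-\theta\log t}e^{\cA(t-1)}g\in\cP^\infty(\cY_-)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) follows from Proposition \ref{p:L} and Lemma \ref{l:conv}.

For (ii), let $h=-\theta\log(t/s)$ and $\tau=t-s$. By Taylor's theorem and Proposition \ref{p:A},
\[
\Big\|T_he^{\cA\tau}g-\sum_{j<J}\frac{h^j}{j!}\partial_\xi^je^{\cA\tau}g\Big\|_{C^k_{\kappa,-\kappa}}\leq C|h|^Je^{\kappa|h|}\langle\tau\rangle^{-(J+1)/2}\|g\|_{C^{k+J}_{-\kappa,\kappa}}.
\]
If $s\leq t/2$, then $|h|^Je^{\kappa|h|}\leq Ct$, because $\kappa\theta<1$. If $s\geq t/2$, then $|h|\leq C\tau/t$. In both cases the factor multiplying the norm of $g$ is at most $Ct^{(1-J)/2}$, so the remainder contributes $\rO(t^{(3-J)/2})$ to $\cK g$. The term $j=0$ gives $\cK_0g$, which is in $\cP^\infty$ if $\beta=\infty$. The terms $j\geq1$ lie in $\cP^{\beta+1/2}$ by Proposition \ref{p:A} and Lemma \ref{l:conv}. Since $J$ is arbitrary, (ii) follows. The same Taylor expansion with $s=1$ proves (iii).
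\end{proof}

\section{Nonlinear expansions --- proof of Theorem \ref{t:close}}\label{s:nl}

Let $u$ be a bounded steep solution satisfying \eqref{e:conv} or \eqref{e:close}. For $t\geq1$,
\begin{align}
U_t=A(\partial_\xi)U+N(U)-\frac\theta tU_\xi. \label{e:U}
\end{align}
We set $v=\omega(U-q)$ and
\[
\cN(v)=\omega\big[N(q+\omega^{-1}v)-N(q)-N'(q)\omega^{-1}v\big].
\]

\begin{lemma}\label{l:reg}
For every $k$, the function $v$ and all its time derivatives are bounded in $C^k_{0,-\kappa}$ for $t\geq1$. Also, $u(\cdot,t)\in C^k_{0,\eta+\kappa}$, locally uniformly in $t>0$.
\end{lemma}
\begin{proof}
Since $u$ is bounded, so are its derivatives for $t\geq t_0>0$. Writing $f(u)=V(x,t)u$, we see that $u$ solves a linear parabolic system with bounded coefficients. Such a system preserves exponential weights on finite time intervals and is smoothing in weighted norms. This proves the second claim. Together with \eqref{e:conv} or \eqref{e:close}, it shows that $U$ is bounded in $C^0_{0,\eta-\kappa}$. Smoothing on unit time intervals and \eqref{e:U} then give the first claim.
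\end{proof}

\subsection{Far-field/core decomposition in the delayed frame}

Let $a(t)=t^{-3/2}$ and $Z=av$. By \eqref{e:U},
\begin{align}
Z_t=\cL Z+a\cN(v)+E,\qquad E=a'v-\frac\theta t\,a\,\omega U_\xi. \label{e:Z}
\end{align}
The term $E$ is not localized on the right. To remove it, we consider the far-field part $W=a\chi\omega U$ of the solution. Since $a'=-\eta\theta a/t$, it satisfies
\begin{align}
W_t=\cA W-\frac\theta tW_\xi+a\,(g_0+g_1), \label{e:W}
\end{align}
where
\begin{align*}
g_0&=\chi\omega N(q)-[\cA,\chi](\omega q),\\
g_1&=\chi\big(N'(q)v+\cN(v)\big)-[\cA,\chi]v+\frac\theta t\chi'\omega U.
\end{align*}
Both functions are supported in $\xi\geq0$ and bounded in $\cY_+$, and $W(1)\in\cY_+$ by Lemma \ref{l:reg}. Therefore
\begin{align}
W=F+\cK(ag_0+ag_1),\qquad F(t)=T_{-\theta\log t}e^{\cA(t-1)}W(1). \label{e:Wduh}
\end{align}
We define the far-field correction $H=\chi Z-\cK_0(ag_1)$. Since $\chi Z=W-a\chi\omega q$, equation \eqref{e:Wduh} gives
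\begin{align}
H=F+\cK(ag_0)-a\chi\omega q+(\cK-\cK_0)(ag_1). \label{e:H}
\end{align}
Here the unknown $v$ enters only through the operator $\cK-\cK_0$, which gains half a power of $t$. On the other hand, \eqref{e:Z} and the definition of $H$ give
\[
(\partial_t-\cA)H=\chi E-\frac\theta t\,a\chi'\omega U,\qquad H(1)=\chi Z(1).
\]
Consequently $(\partial_t-\cL)(Z-\chi H)=a\cN(v)+r$, where
\begin{align}
r=(1-\chi^2)E+\frac\theta t\,a\chi\chi'\omega U+\cM H \label{e:r}
\end{align}
takes values in the localized space $\cX_+$. Duhamel's formula now yields
\begin{align}
Z=S+\cR\big(a\cN(v)\big),\qquad S=\chi H+e^{\cL(t-1)}(1-\chi^2)Z(1)+\cR r. \label{e:core}
\end{align}

\begin{lemma}\label{l:gain}
We have $S\in\cP^2(\cX_-)$. If $v\in\cP^\beta(\cX_-)\cap\cO^{1/2}(\cX_-)$ for some $\beta\geq1/2$, then $S\in\cP^{\beta+2}(\cX_-)$ and $\cN(v)\in\cP^{\beta+1/2}(\cX_+)$.
\end{lemma}
\begin{proof}
We begin with $\cN(v)$. Write $v=v_1+v_2$, where $v_1$ is a finite expansion and $v_2\in\cO^\beta$. Both are in $\cO^{1/2}$. We Taylor expand $N$ at $q$ to order $J$. For $2\leq j<J$, the term $\omega^{1-j}N^{(j)}(q)(v,\dots,v)/j!$ lies in $\cP^{\beta+1/2}(\cX_+)$, because every product that contains $v_2$ has a second factor in $\cO^{1/2}$. The remainder is $\omega^{1-J}$ times a $J$-linear expression in $v$. Its coefficients are bounded, with all derivatives, since $U$ and $q$ are. It therefore lies in $\cO^{J/2}(\cX_+)$, and we take $J$ large.

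Thus $g_1\in\cP^\beta(\cY_+)$. With $\beta=0$, the inclusions $v\in\cP^\beta(\cX_-)$ and $g_1\in\cP^\beta(\cY_+)$ hold without further assumptions, by Lemma \ref{l:reg}. In either case $ag_1\in\cP^{\beta+3/2}(\cY_+)$. Then \eqref{e:H} and Proposition \ref{p:duh} give $H\in\cP^{\beta+2}(\cY_-)$. The first two terms of \eqref{e:r} are supported in $\xi\leq1$ and lie in $\cP^{\beta+5/2}(\cX_+)$. Hence $r\in\cP^{\beta+2}(\cX_+)$. Propositions \ref{p:L} and \ref{p:duh} now give $S\in\cP^{\beta+2}(\cX_-)$.
\end{proof}

\subsection{A first decay estimate}

\begin{lemma}\label{l:first}
There is $v^0\in\cX_-$ such that
\begin{align}
v(t)=v^0+\int_0^{t/2}e^{\cL\tau}\cN(v(t-\tau))\,d\tau+\cO^{1/2}(\cX_-). \label{e:first}
\end{align}
\end{lemma}
\begin{proof}
By Lemma \ref{l:reg}, $\cN(v)$ is bounded in $\cX_+$. We split $\cR(a\cN(v))=I_1+I_2$ as in Lemma \ref{l:conv}, so that $I_1\in\cP^2$. For $\tau\leq t/2$ we have $t^{3/2}a(t-\tau)=1+\rO(\tau/t)$. By Proposition \ref{p:L}, $t^{3/2}I_2$ therefore differs from the integral in \eqref{e:first} by $\rO(t^{-1/2})$.

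It follows from \eqref{e:core} and Lemma \ref{l:gain} that $v$ minus this integral lies in $\cP^{1/2}$. This difference is also bounded, so it equals a constant plus $\cO^{1/2}$.
\end{proof}

We use the following observation twice. Suppose that $b\geq0$ is bounded, that $0<\mu<1$, and that, for large $t$,
\begin{align}
b(t)\leq\tfrac12\sup_{t/2\leq s\leq t}b(s)+Ct^{-\mu}. \label{e:rec}
\end{align}
Then $b^*(t)=\sup_{s\geq t}b(s)$ satisfies $b^*(t)\leq\frac12b^*(t/2)+Ct^{-\mu}$. Iterating, we find $b=\rO(t^{-\mu})$.

\begin{prop}\label{p:half}
If \eqref{e:conv} holds, then $v\in\cO^{1/2}(\cX_-)$.
\end{prop}
\begin{proof}
Fix $\delta\in(0,\delta_0]$ and set $b(t)=\|v(t)\|_{C^0_{\delta,-\kappa}}$. As in \cite{GS}, we estimate one factor of the nonlinearity in the weighted norm and the other uniformly on the left. On $\xi\geq-\delta^{-1}\log t$ we use $|\cN(v)|\leq C\omega^{-1}|v|^2$ and \eqref{e:conv}. On the remaining half line, $\cN(v)$ is bounded and the weight is at most $1/t$. This gives
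\[
\|\cN(v(t))\|_{C^0_{\delta,\kappa}}\leq\mathrm o(1)\,b(t)+C/t.
\]
The same splitting shows that $b(t)\to0$, so $v^0=0$ in \eqref{e:first}. By Proposition \ref{p:L}, $b$ satisfies \eqref{e:rec} for every $\mu<1/2$. Thus $v\in\cO^{1/2}(C^0_{\delta,-\kappa})$. Since $v$ is bounded in $C^k_{\delta,-\kappa}$ for arbitrarily large $k$, interpolation extends this to all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:close}]
We take $\Delta=\{0\}$ and write $\|\cdot\|$ for the norm of $C^0_{0,-\kappa}$. After renaming $\eps$, we have $\|v(t)\|\leq\eps$ for large $t$. On the unit ball,
\[
\|\cN(v)-\cN(\tilde v)\|_{C^0_{0,\kappa}}\leq C(\|v\|+\|\tilde v\|)\,\|v-\tilde v\|.
\]
For small $\eps$, equation \eqref{e:first} gives $\|v^0\|\leq2\eps$. The map
\[
\tilde v\mapsto v^0+\int_0^\infty e^{\cL\tau}\cN(\tilde v)\,d\tau
\]
is then a contraction of the ball of radius $3\eps$. Let $v_\infty$ be its fixed point. The part $\tau\geq t/2$ of the last integral is $\rO(t^{-1/2})$. Subtracting the fixed point equation from \eqref{e:first}, we see that $b(t)=\|v(t)-v_\infty\|$ satisfies \eqref{e:rec} for $\mu<1/2$. Hence $v(t)\to v_\infty$.

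By Lemma \ref{l:reg} and interpolation, all spatial derivatives converge as well, and $v_t\to0$. So $q_\infty=q+\omega^{-1}v_\infty$ is a traveling wave, that is, $\cL v_\infty=-\cN(v_\infty)$. Lemma \ref{l:iso} gives $\|v_\infty\|_{C^{2m}_{0,-\kappa}}\leq C\eps$.

Choose $h=\rO(\eps)$ with $pq_\infty(h)=pq(0)$, and put $\tilde v=\omega(T_hq_\infty-q)$. Then $\|\tilde v\|\leq C\eps$, $\cL\tilde v=-\cN(\tilde v)$, and $p\tilde v(0)=0$. By Lemma \ref{l:iso}, $\|\tilde v\|\leq C\|\tilde v\|^2$, so $\tilde v=0$ for small $\eps$. Thus \eqref{e:conv} holds with $x_0$ replaced by $x_0+h$.
\end{proof}

\subsection{Expansion to all orders}

\begin{prop}\label{p:all}
If \eqref{e:conv} holds, then $v\in\cP^\infty(\cX_-)\cap\cO^{1/2}(\cX_-)$.
\end{prop}
\begin{proof}
By Proposition \ref{p:half}, $v\in\cO^{1/2}\subset\cP^{1/2}$. Suppose that $v\in\cP^\beta$ with $\beta\geq1/2$. By Lemma \ref{l:gain}, both $S$ and $a\cN(v)$ lie in $\cP^{\beta+2}$. By \eqref{e:core} and Proposition \ref{p:duh}(i), so does $Z$. Hence $v=t^{3/2}Z\in\cP^{\beta+1/2}$, and the claim follows by induction.
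\end{proof}

\section{Universal coefficients --- proof of Theorem \ref{t:main}}\label{s:coeff}

From now on we assume \eqref{e:steep} and \eqref{e:conv}, and we write $X(t)=\sigma(t)-c_*t$.

\subsection{Position and profile}

\begin{prop}\label{p:shape}
The functions $\Theta$ and $y$ have complete expansions, which may be differentiated in $t$. The polynomial $\Theta_0$ is constant, \eqref{e:shape} holds, and
\begin{align}
\omega y=-\frac\theta t\,\omega q_1+\cO^{3/2}(\cX_-). \label{e:y1}
\end{align}
\end{prop}
\begin{proof}
Put $h=\sigma-\sigma_0$ and $\tilde\alpha=\alpha-\alpha_0$. Equation \eqref{e:level} reads
\[
e^{-i\tilde\alpha}pU(h,t)=pq(0).
\]
For $U=q$, its linearization $(h,\tilde\alpha)\mapsto pq'(0)h-ipq(0)\tilde\alpha$ is invertible. By the implicit function theorem, Lemma \ref{l:reg}, and Proposition \ref{p:half}, the solution $(h,\tilde\alpha)$ is smooth for large $t$, has bounded derivatives, and lies in $\cO^{1/2}$.

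Taylor expansion expresses $(h,\tilde\alpha)$ through $pv(0,t)$ and terms at least quadratic in $(h,\tilde\alpha,v)$. As in Lemma \ref{l:gain}, $(h,\tilde\alpha)\in\cP^\beta$ therefore implies $(h,\tilde\alpha)\in\cP^{\beta+1/2}$. This proves \eqref{e:exp}, with $\Theta_0=\eta x_0+i\alpha_0$. Expanding $y=e^{-i\tilde\alpha}T_hU-q$ in $(h,\tilde\alpha)$ then gives $\omega y\in\cP^\infty(\cX_-)\cap\cO^{1/2}(\cX_-)$.

The remainders in these expansions decay at arbitrarily high rates and have bounded time derivatives of every order. Interpolation on the intervals $[t,t+1]$ shows that the expansions may be differentiated. In particular, $X'+\theta/t$, $\alpha'$, and $\omega y_t$ lie in $\cO^{3/2}$.

The profile satisfies $py(0,t)=0$ and
\begin{align}
\cL(\omega y)=\omega\big[y_t-X'(q'+y_\xi)+i\alpha'(q+y)\big]-\cN(\omega y). \label{e:y}
\end{align}
The right side lies in $\cO^1(\cX_-)$, so $\omega y\in\cO^1(\cX_-)$ by Lemma \ref{l:iso}. The right side is then $\theta\omega q'/t+\cO^{3/2}$, which gives \eqref{e:y1}. Lemma \ref{l:iso} also gives the existence and uniqueness of $q_1$ and $q_2$.

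By \eqref{e:y1}, $\omega y=\rO(t^{-1})$ and $\omega y_t=\rO(t^{-2})$. The right side of \eqref{e:y} is therefore $\omega(-X'q'+i\alpha'q)+\rO(t^{-2})$, and \eqref{e:shape} follows.
\end{proof}

\subsection{A Laplace transform identity}

For small $\gamma>0$, let $z=z_1(-\gamma)$. Then $\Lambda(z)=\gamma^2$, $\Re z<0$, and
\begin{align}
z=b_1\gamma+b_2\gamma^2+\rO(\gamma^3),\qquad b_1=-\frac1{\sqrt D},\qquad b_2=-\frac{D_3}{2D^2}.
\end{align}
We call a function of $\gamma>0$ \emph{regular} if it is the sum of a function analytic at $\gamma=0$ and a term $\rO(\gamma^{7/2})$. Below, $\Re\Theta_1$ is obtained by taking real parts of the coefficients of $\Theta_1$.

\begin{lemma}\label{l:laplace}
There is a polynomial $Q(\cdot;z)$, with coefficients analytic in $z$ and with $Q(\cdot;0)=\Theta_2+\frac12\Theta_1^2+\mathrm{const}$, such that
\begin{align}
\int_1^\infty e^{-\gamma^2t}\,t^{-3/2-\theta z}\Big[1+\Big(\Theta_1+\frac z\eta\Re\Theta_1\Big)(\log t)\,t^{-1/2}+Q(\log t;z)\,t^{-1}\Big]dt \label{e:J}
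\end{align}
is regular.
\end{lemma}
\begin{proof}
Let $w(z)$ be an analytic left eigenvector of $A(-\eta-z)$ for the eigenvalue $\Lambda(z)$. By algebraic simplicity we may assume $w(0)e_0=1$. For small complex $z$, set
\[
M(z,t)=\int_\R e^{(\eta+z)x}\,w(z)\,u(x+c_*t,t)\,dx.
\]
By Lemma \ref{l:reg}, $M(\cdot,t)$ is analytic near $z=0$ for each $t>0$. Integrating by parts and using gauge invariance, we find for large $t$ that
\begin{align}
M_t=\Lambda(z)M+e^{\Theta(t)+zX(t)}\Psi(z,t),\qquad\Psi(z,t)=\int_\R e^{(\eta+z)\xi}\,w(z)N(q+y)\,d\xi. \label{e:M}
\end{align}

By \eqref{e:Wduh} and the last statement of Proposition \ref{p:A}, $W$ is bounded in $L^\infty$. Hence $e^{\eta x}u(x+c_*t,t)$ is bounded uniformly in $x$ and $t\geq1$. As $u$ is also bounded, $M(z,t)$ is bounded in $t$ for each small $z$ with $\Re z<0$. Taking $z=z_1(-\gamma)$ and integrating \eqref{e:M} from a large $t_0$, we obtain
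\begin{align}
\int_{t_0}^\infty e^{-\gamma^2t}e^{\Theta(t)+zX(t)}\Psi(z,t)\,dt=-e^{-\gamma^2t_0}M(z,t_0). \label{e:id}
\end{align}
The right side is analytic at $\gamma=0$.

By \eqref{e:y1}, $\Psi(z,t)=\Psi_0(z)+\Psi_1(z)/t+\cO^{3/2}$, uniformly for small complex $z$, with $\Psi_0$ and $\Psi_1$ analytic. For small real $z<0$, the traveling wave equation and Hypothesis \ref{h:2} give
\[
\Psi_0(z)=-\Lambda(z)\int_\R e^{(\eta+z)\xi}\,w(z)q\,d\xi=-\Lambda(z)\big(z^{-2}+\rO(|z|^{-1})\big).
\]
Thus $\Psi_0(0)=-D\neq0$.

We divide \eqref{e:id} by $e^{\Theta_0+zx_0}\Psi_0(z)$ and insert \eqref{e:exp}, using $X=\Re\Theta/\eta$. The integrand becomes that of \eqref{e:J} plus $e^{-\gamma^2t}\varrho(t,z)$. Here $\varrho$ is analytic in $z$, and $|\varrho|\leq Ct^{-23/8}$ on a small disk. Since $|e^{-s}-1+s|\leq s^{7/4}$ for $s\geq0$, the contribution of $\varrho$ is regular. Changing the lower limit from $t_0$ to $1$ adds an analytic function.
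\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:shape}, it remains to prove \eqref{e:coeff}. Let $l=\log\gamma^2$. We expand \eqref{e:J} in the functions $\gamma^jl^k$. By Lemma \ref{l:laplace}, the coefficients with $j\leq3$ and $k\geq1$ must vanish.

For noninteger $\mu$,
\[
I(\mu):=\int_1^\infty e^{-\gamma^2t}t^{-\mu}dt=\Gamma(1-\mu)\gamma^{2\mu-2}+\sum_{j\geq0}\frac{(-\gamma^2)^j}{j!\,(\mu-1-j)}.
\]
Modulo functions analytic near $(\epsilon,\gamma)=(0,0)$, this gives
\begin{align}
I(\tfrac32+\epsilon)&\equiv\Gamma(-\tfrac12-\epsilon)\,\gamma\,e^{\epsilon l}, \label{e:I1}\\
I(2+\epsilon)&\equiv\frac{\gamma^2}{\epsilon}\Big(\frac{\Gamma(1-\epsilon)}{1+\epsilon}\,e^{\epsilon l}-1\Big), \label{e:I2}\\
I(\tfrac52+\epsilon)&\equiv\Gamma(-\tfrac32-\epsilon)\,\gamma^3e^{\epsilon l}. \label{e:I3}
\end{align}
Each factor $\log t$ in the integrand corresponds to applying $-\partial_\epsilon$. After differentiating, we set $\epsilon=\theta z=\rO(\gamma)$.

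Let $\psi=\Gamma'/\Gamma$, and let $\gamma_E$ be Euler's constant. Up to $\rO(\gamma^{7/2})$, the terms containing $l$ in \eqref{e:I1} and \eqref{e:I2} are, respectively,
\begin{align}
-2\sqrt\pi\,\gamma\Big[\epsilon l+\epsilon^2\Big(\frac{l^2}2-\psi(-\tfrac12)\,l\Big)\Big]
\qquad\text{and}\qquad
\gamma^2\Big[l+\epsilon\Big(\frac{l^2}2+(\gamma_E-1)\,l\Big)\Big]. \label{e:logs}
\end{align}

We first consider order $\gamma^2$. A term $(\log t)^k$ in $\Theta_1$ contributes, by \eqref{e:I2}, $\gamma^2$ times a polynomial in $l$ of degree exactly $k+1$. The only other logarithmic term at this order is $-2\sqrt\pi\,\theta b_1\gamma^2l$. Hence $\Theta_1$ is constant, and
\[
\Theta_1=2\sqrt\pi\,\theta b_1=-\frac{3\sqrt\pi}{\eta\sqrt D}.
\]

We next consider order $\gamma^3$. We multiply the second expression in \eqref{e:logs} by $\Theta_1+z\,\Re\Theta_1/\eta$ and add the first. The terms $\gamma^3l^2$ cancel. Since $\psi(-\frac12)=2-\gamma_E-2\log2$, what remains is
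\begin{align}
2\sqrt\pi\Big[-\theta b_2+\theta^2b_1^2(1-2\log2)+\frac\theta\eta\,b_1\Re b_1\Big]\gamma^3l. \label{e:third}
\end{align}
Because $\Theta_1$ is constant, $Q(\cdot;0)$ equals $\Theta_2$ plus a constant. By \eqref{e:I3}, a term $(\log t)^k$ in $\Theta_2$ contributes $\gamma^3$ times a polynomial in $l$ with leading term $\Gamma(-\frac32)(-l)^k$. Hence $\Theta_2=B\log t+\mathrm{const}$ for some $B$. Its contribution $-\frac43\sqrt\pi B\gamma^3l$ must cancel \eqref{e:third}. Using $\theta=3/(2\eta)$ and $b_1\Re b_1=(1+D/|D|)/(2D)$, we conclude that
\[
B=\frac32\Big[\frac{\theta D_3}{2D^2}+\frac{\theta^2}D(1-2\log2)+\frac{\theta}{2\eta D}\Big(1+\frac D{|D|}\Big)\Big]
=\frac9{8\eta^2D}\Big(4+\frac D{|D|}-6\log2+\frac{\eta D_3}D\Big).
\]
This is \eqref{e:coeff}.
\end{proof}

\end{document}
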